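\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pps}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Counting and mixing without conjugate points]{A Crofton approach to the prime geodesic theorem and exponential mixing for surfaces without conjugate points}
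\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed orientable surface of genus at least two, with a smooth Riemannian metric without conjugate points. We prove that the number of primitive free homotopy classes of length at most $T$ is $\li(e^{hT})+O(e^{(h-\delta)T})$, and that the measure of maximal entropy of the geodesic flow mixes exponentially. The flow is not assumed to be Anosov; in particular, all metrics of non-positive curvature are covered. As in the work of Finamore and Leguil on Sinai billiards, the missing hyperbolicity is replaced by the positivity of the Liouville current at infinity. Positivity gives a transfer operator on functions of bounded variation, whose high frequencies are controlled by a reparametrisation of pencils of geodesics and an uncertainty principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

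The closed geodesics of a surface of higher genus proliferate exponentially, and it is a classical problem to count them precisely. Let $S$ be a closed orientable surface of genus at least two, with a $C^\infty$ metric without conjugate points. Write $\varphi_t$ for its geodesic flow on $T^1S$ and $h>0$ for the topological entropy. Three closely related objects describe the situation:
\begin{enumerate}
\item[$\bullet$] {\bf The counting function.} All closed geodesics in a non-trivial free homotopy class $\alpha$ have the same length $\ell(\alpha)$. We let $\pi(T)$ be the number of primitive oriented classes with $\ell(\alpha)\le T$.
\item[$\bullet$] {\bf The zeta function.} This is the product $\zeta(s)=\prod_\alpha(1-e^{-s\ell(\alpha)})^{-1}$ over primitive oriented classes. It converges for $\re s>h$.
\item[$\bullet$] {\bf The measure of maximal entropy.} The flow has a unique invariant probability measure $m$ of entropy $h$~\cite{CKW1}.
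\end{enumerate}
How accurately does the entropy predict $\pi(T)$, and how fast does $m$ mix?

For hyperbolic surfaces, Huber~\cite{Hub} obtained the asymptotics of $\pi(T)$ with an exponentially small relative error. In variable negative curvature, Margulis~\cite{Mar} proved that $\pi(T)\sim e^{hT}/hT$. Exponential mixing on negatively curved surfaces is due to Dolgopyat~\cite{Dol}, and Pollicott and Sharp~\cite{PS} deduced the exponential error term from his estimates. Exponential mixing of equilibrium states is now known for all smooth mixing Anosov flows in dimension three~\cite{TZ}.

Beyond the Anosov case, the results are qualitative. In non-positive curvature, Knieper~\cite{Kni} proved that $m$ is unique, Babillot~\cite{Bab} that it is mixing, and Ricks~\cite{Ric} that the Margulis asymptotics hold. Climenhaga, Knieper and War~\cite{CKW1,CKW2} extended these three statements to surfaces without conjugate points. Their work is the closest to ours. To our knowledge, neither an exponential error term nor exponential mixing was available in this setting, even for general metrics of non-positive curvature. For smooth surface diffeomorphisms, exponential mixing and a prime orbit theorem have been obtained in~\cite{BCS2} and~\cite{LT}. A flow presents the further difficulty of high frequencies in the time direction. For the flows considered here, two obstacles stand in the way of Dolgopyat's method:
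\begin{enumerate}
\item[$\bullet$] distinct geodesics may bound a strip, so that the flow need not be expansive and the Busemann cocycle need not be H\"older continuous at infinity;
\item[$\bullet$] the stable and unstable bundles may coincide, and may even be discontinuous~\cite{BBB}.
\end{enumerate}

Our starting point comes from a different problem. To prove a marked length rigidity theorem for Sinai billiards, Finamore and Leguil~\cite{FL} work with a geodesic flow which is not Anosov, on a Gromov-hyperbolic plane cut by disjoint walls. Following Otal~\cite{Ota}, they move to the circle at infinity, where distances and cross-ratios are masses of one positive measure, the Liouville current. We use the same principle to count orbits. It is the idea that we borrow: the form of the Crofton formula that we need is proved below.

Our main results are the following, where $\li(x)=\int_2^xdt/\log t$.

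\begin{theoalph}\label{thm:A}
Let $S$ be a closed orientable $C^\infty$ Riemannian surface of genus at least two without conjugate points. There is $\delta>0$ such that
\[
\pi(T)=\li(e^{hT})+O\bigl(e^{(h-\delta)T}\bigr).
\]
Moreover, $(s-h)\zeta(s)$ extends to a holomorphic function without zeros on $\{\re s>h-\delta\}$.
\end{theoalph}

\begin{theoalph}\label{thm:B}
Let $S$ be as in Theorem~\ref{thm:A}. For every $a\in(0,1]$ there are $C,c>0$ such that, for all $a$-H\"older functions $\Phi,\Psi$ on $T^1S$ and all $\tau\ge0$,
\[
\Bigl|\int\Phi\cdot\Psi\circ\varphi_\tau\,dm-\int\Phi\,dm\int\Psi\,dm\Bigr|\le Ce^{-c\tau}\|\Phi\|_{C^a}\|\Psi\|_{C^a}.
\]
\end{theoalph}

\medskip
\noindent\textbf{Outline of the proof.} Both theorems are consequences of a bound on a family of transfer operators in a vertical strip. There are four steps.

\emph{Walls and bounded variation.} The lifts of a separating closed geodesic code the flow by a full shift on a countable alphabet (Section~\ref{sec:prelim}). By the Crofton formula, all Birkhoff sums of the roof function have uniformly bounded variation (Lemma~\ref{lem:coding}). This takes the place of H\"older continuity.

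\emph{Typical pencils.} We follow a circle as its radius grows. Outside an exponentially small set of directions, it has controlled geometry at all times, and the orbit points are spread out at nearly all angular scales (Proposition~\ref{pps:pencil}). The tool is Yomdin's reparametrisation~\cite{Yom}, in the form given to it by Burguet~\cite{Bur}. The principle that stretches without expansion carry no entropy also appears in~\cite{BCS1}.

\emph{Oscillation of the cross-ratio.} The Liouville mass of a small typical box of geodesics is a product of two angles, up to a negligible error. An uncertainty principle then gives cancellation in sums of $e^{ib\,d(x,y)}$ (Theorem~\ref{thm:bilinear}). That such principles yield spectral gaps is an idea of Dyatlov and Zahl~\cite{DZ}. Our version adapts the induction on scales of Dyatlov and Jin~\cite{DJ}.

\emph{From cancellation to a spectral gap.} In Section~\ref{sec:gap} we combine this with the classical theory of transfer operators on functions of bounded variation~\cite{HK,BK}, and deduce both theorems.

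\medskip
The proof leaves the following questions open.

\begin{qst}
Does Theorem~\ref{thm:A} hold for every smooth metric on $S$, if $\ell(\alpha)$ is the length of a shortest representative? The current is still positive, but circles acquire corners at the cut locus.
\end{qst}

\begin{qst}
Do the theorems hold for $C^3$ metrics? Our proof uses finitely many derivatives, but their number depends on the metric.
\end{qst}

\section{Preliminaries on surfaces without conjugate points}\label{sec:prelim}

Let $X$ be the universal cover of $S$, $d$ its distance, $\B(z,r)$ its balls, and $\Gamma$ the deck group. The letters $C,c$ denote positive constants which may change from line to line, and $\asymp$ means equality up to such constants.

\subsection{The circle at infinity}
We use the following known facts. For (F1) and (F2), see~\cite{Gre,Ebe,CKW1}; for (F3), see~\cite{Coo,FM}.
\begin{enumerate}[label=(F\arabic*)]
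\item Every exponential map of $X$ is a diffeomorphism, so all geodesics are minimising. The space $X$ is Gromov-hyperbolic, and $X\cup\partial X$ is a closed disc. For each $x$, the endpoint map $T^1_xX\to\partial X$ is a homeomorphism. In particular, two distinct geodesics which meet have linked endpoints. Any two distinct points of $\partial X$ are joined by at least one geodesic. The Busemann cocycle $B_\xi(x,y)=\lim_{z\to\xi}[d(x,z)-d(y,z)]$ exists and is continuous. Its gradient in $y$ is the unit vector pointing to $\xi$.
\item In polar coordinates at any point, the metric is $dt^2+J_t(\theta)^2d\theta^2$, with $J_t>0$ for $t>0$ and $|\partial_t\log J_t|\le C$ for $t\ge1$.
\item A ball of radius $r$ has area at most $Ce^{hr}$ and contains at most $Ce^{hr}$ points of a $\Gamma$-orbit. There is an equivariant family of fully supported finite measures $\nu_x$ on $\partial X$ with $d\nu_x/d\nu_y(\xi)=e^{-hB_\xi(x,y)}$. For each large fixed $r$, the shadow of $\B(z,r)$ seen from $x$ has $\nu_x$-measure $\asymp e^{-hd(x,z)}$. The Poincar\'e series of a non-elementary quasi-convex subgroup of $\Gamma$ diverges at its critical exponent.
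\end{enumerate}

The next lemma is the form in which we use the Liouville current.

\begin{lem}[Crofton formula]\label{lem:crofton}
Let $x\ne y$ be points of $X$.
\begin{enumerate}[label=(\roman*)]
\item If $z$ lies on the ray $[x,\xi)$, then $B_\xi(x,y)\ge d(x,z)-d(y,z)$.
\item The function $\xi\mapsto B_\xi(x,y)$ is monotone on each of the two arcs bounded by the endpoints of the line $xy$. Thus its total variation is $4d(x,y)$, and its variation on any arc is at most three times its oscillation there.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), write $B_\xi(x,y)=d(x,z)+B_\xi(z,y)$. For (ii), let $\xi,\xi'$ be interior to the same arc, with $\xi'$ nearer to the endpoint beyond $y$. The rays $[x,\xi')$ and $[y,\xi)$ must cross at some point $z$. Applying (i) twice gives $B_{\xi'}(x,y)\ge d(x,z)-d(y,z)\ge B_\xi(x,y)$. At the two endpoints the function equals $\pm d(x,y)$.
\end{proof}

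\subsection{Walls and the symbolic space}
Choose a closed geodesic in the class of an essential separating simple curve. Its lifts are called \emph{walls}. Their endpoints are distinct and unlinked, so the walls are disjoint by (F1), and they lie at mutual distance at least $c$. The components of their complement are the \emph{chambers}. Fix a wall $w$ and a point $o\in w$, and put $|g|=d(o,go)$. Let $\Gamma_1,\Gamma_2$ be the stabilisers of the two chambers adjacent to $w$, and $\Gamma_0=\Gamma_1\cap\Gamma_2$ the stabiliser of $w$. Call the side of the second chamber \emph{positive}, and transport this co-orientation to all walls. Let $\Omega\subset\partial X$ be the closed arc on the positive side of $w$.

A \emph{successor} of a wall is a wall on its positive side, separated from it by exactly one wall. In each $\Gamma_0$-orbit of successors of $w$, choose one wall $w'$. Choose also $e\in\Gamma$ such that $ew=w'$ and $eo$ is within a fixed distance of a point of $w'$ nearest to $w$. Let $E$ be the union of the cosets $\Gamma_0e$. Then $e\mapsto ew$ is a bijection from $E$ onto the successors of $w$.

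We identify a word $u\in E^n$ with the product of its letters. The arcs $u\Omega$, $u\in E^n$, are pairwise disjoint. Along an infinite word they decrease to a point, since the walls leave every compact set. This identifies $E^{\mathbb N}$ with an ordered set $\Lambda\subset\Omega$, in which each cylinder $[u]=u\Lambda=\Lambda\cap u\Omega$ is an interval.

A sequence $\omega\in E^{\Z}$ defines elements $g_0=1$, $g_{i+1}=g_i\omega_i$, and a chain of successive walls $w_i=g_iw$. Since $\Gamma_0E=E$, the pair $(w_{i-1},w_i)$ determines $g_i$ equivariantly. Hence $E^{\Z}$ is in bijection with the set of $\Gamma$-orbits of such chains. The shift is denoted by $\sigma$. Finally, for $\xi\in\Omega$ set
\[
F_u(\xi)=B_\xi(u^{-1}o,o),\qquad\text{so that}\qquad F_{uv}(\xi)=F_u(v\xi)+F_v(\xi).
\]

\begin{lem}\label{lem:coding}
There are $D,\eps_0>0$ and $\vartheta<1$ with the following properties.
\begin{enumerate}[label=(\roman*)]
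\item For $e\in E$, every segment from $w$ to $ew$ passes within $D$ of $eo$.
\item For $u\in E^n$ we have $|u|\ge cn$, $|u|-2D\le F_u\le|u|$ and $\Var_\Omega F_u\le6D$.
\item $\nu_o(\Lambda)>0$. The normalised restriction $\nu$ of $\nu_o$ to $\Lambda$ satisfies $\nu(uA)=\int_Ae^{-hF_u}d\nu$.
\item For $0\le\eps\le\eps_0$,
\[
\sum_{u\in E^n}e^{-(h-\eps)|u|}\le Ce^{C\eps n},\qquad\sup_{u\in E^n}e^{-(h-\eps)|u|}\le\vartheta^n.
\]
\item At most $Ce^{(h-\eps_0)T}$ conjugacy classes of length at most $T$ meet $\Gamma_1\cup\Gamma_2$. The other primitive classes correspond bijectively to the periodic orbits of $\sigma$, and $\ell(u)=F_u(uuu\cdots)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Distinct walls fellow-travel only for a bounded time, by discreteness of $\Gamma$. By hyperbolicity, the nearest-point projection of $w$ to $ew$ therefore has bounded diameter, and every segment from $w$ to $ew$ passes near it.

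(ii) The segment $[o,uo]$ meets more than $n$ walls. By (i), a ray from $o$ to an interior point of $u\Omega$ passes within $D$ of $uo$. This bounds $F_u(\xi)=B_{u\xi}(o,uo)$, and Lemma~\ref{lem:crofton} bounds the variation.

(iii) We first recall an argument from~\cite{DOP}. The subgroup $\Gamma_i$ is quasi-convex and has a domain of discontinuity in $\partial X$, so some arc $U$ has pairwise disjoint $\Gamma_i$-translates. As $\nu_o(gU)\ge e^{-h|g|}\nu_o(U)$, the Poincar\'e series of $\Gamma_i$ converges at $h$. By (F3), it converges at some $h-\eps_0>0$. By the shadow estimate and Borel--Cantelli, the limit sets of the conjugates of $\Gamma_i$ are null. A ray to any other point crosses infinitely many walls, so that point lies in $\Gamma\Lambda$. Hence $\nu_o(\Lambda)>0$, and the formula follows from (F3).

(iv) The segment $[o,eo]$ crosses the wall between $w$ and $ew$. Thus $e=g_2g_1$ with $g_i\in\Gamma_i$ and $|e|\ge|g_1|+|g_2|-C$, and so $\sum_{e}e^{-(h-\eps_0)|e|}<\infty$. By (ii), the first sum is at most $C^n$ when $\eps=\eps_0$. By (iii), it is bounded when $\eps=0$. H\"older's inequality gives the intermediate values. The second bound follows from $|u|\ge cn$.

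(v) If the axis of $g\in\Gamma_i$ lies in the chamber, then a $\Gamma_i$-conjugate $g'$ of $g$ has $|g'|\le\ell(g)+C$. The remaining classes in $\Gamma_i$ are powers of the separating curve. This gives the count. The axis of any other element crosses a periodic chain of walls, and the bijection between chains and sequences gives the correspondence. Lastly, $B_\xi(o,uo)=\ell(u)$ at the attracting fixed point $\xi$ of $u$.
\end{proof}

\section{Pencils of geodesics}\label{sec:pencils}

Fix $D_1=2D+2+\operatorname{diam}S$. We use polar coordinates $(r_o,\theta_o)$ at $o$, and write $\gamma_\theta$ for the ray of direction $\theta$. Given $R$, let $\fn$ be the measure on the circle of directions which counts the points $y\in\Gamma o$ with $|d(o,y)-R|\le D_1$.

\begin{dfn}\label{dfn:spread}
A \emph{grid} is a sequence $(\cP_k)_{k\ge0}$ of nested finite partitions into intervals, those of $\cP_k$ having length at most $2^{-k}$. The atom containing $\theta$ is denoted by $\cP_k(\theta)$. Given a measure, an atom of $\cP_k$ is \emph{$\kappa$-spread} if each of its subintervals of length at most $\kappa2^{-k}$ carries at most half of its mass.
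\end{dfn}

The goal of this section is the following statement.

\begin{pps}\label{pps:pencil}
For every $\eps>0$ there are $\kappa,c_0>0$ such that the following holds for all large $R$, with $M=e^{\eps R}$. There are a grid and a set of \emph{typical} directions, whose complement has $\fn$-mass at most $e^{(h-c_0)R}$, such that for typical $\theta$, writing $J_t=J_t(\theta)$:
\begin{enumerate}[label=(\roman*)]
\item $J_{t'}\ge M^{-1}e^{h(t'-t)/2}J_t$ for $1\le t\le t'\le R+D_1$;
\item for $2\le t\le R$, the ball $\B(\gamma_\theta(t),D_1)$ is seen from $o$ under an angle at most $M/J_t$;
\item for $2\le t\le R$, we have $|\nabla^3r_o|\le M$ and $J_t|\nabla^2\theta_o|\le M$ on $\B(\gamma_\theta(t),1/M)$;
\item $\cP_k(\theta)$ is $\kappa$-spread for $\fn$, for all but $\eps R$ of the integers $k\ge0$ with $2^k\le J_R$.
\end{enumerate}
\end{pps}

\subsection{A tree of intervals}
Embed $T^1S$ in a Euclidean space, and extend the generator of $\varphi_t$ to a smooth vector field with compact support. Then $\|D\varphi_t\|\le e^{\lambda|t|}$ for some $\lambda>0$, and $\|D^2\varphi_t\|\le Ce^{C|t|}$. Let $Y_t(\theta)\in T^1S$ be the projection of $\dot\gamma_\theta(t)$. Primes denote derivatives in $\theta$. By (F2), $|Y_t'|\asymp J_t$ for $t\ge1$.

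Given an integer $r\ge3$ and a time $P\ge1$, call an interval $I$ \emph{$n$-bounded} if
\[
|I|^{j-1}\sup_I|Y_{nP}^{(j)}|\le\inf_I|Y_{nP}'|\qquad(2\le j\le r).
\]
This property passes to subintervals, and it implies $\sup_I|Y'_{nP}|\le2\inf_I|Y'_{nP}|$. The following is a simple case of the reparametrisation lemma of~\cite{Bur}; we include a proof.

\begin{lem}\label{lem:yomdin}
One can choose $r$, $P$ and $\rho\in(0,\frac12)$ so that every $n$-bounded interval $I$, with $Y_{nP}(I)$ of length at most $2\rho$, has a partition into at most $e^{hP/2}$ intervals which are $(n+1)$-bounded.
\end{lem}
\begin{proof}
Put $H=e^{\lambda P}$. Rescale $I$ to $[0,1]$, and let $a=\inf|Y'_{nP}|\le2\rho$ and $V=Y'_{(n+1)P}$ in the new variable. Then $|V|\ge a/H$. By the chain rule, $|V^{(j)}|\le2Ha+C_{r,P}a^2\le3Ha$ for $0\le j<r$, provided $\rho$ is small in terms of $r$ and $P$.

Cut $[0,1]$ into $\lceil(30H^2)^{1/(r-1)}\rceil$ equal pieces. On each piece, with the variable rescaled to unit length, $V$ is within $a/(10H)$ of a polynomial $Q$ of degree at most $r-2$, together with its derivatives up to order $r-1$. Thus $a/(2H)\le|Q|\le4Ha$. Cutting where $|Q|^2$ crosses a power of $4$, we get at most $C_rP$ subintervals on which $\sup|Q|\le2\inf|Q|$. On each of these, rescaled again, the equivalence of norms on polynomials gives $|V^{(j)}|\le C_r\inf|V|$ for $j<r$. A last division into $\lceil C_r\rceil$ equal parts produces $(n+1)$-bounded intervals.

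Their number is at most $C_rPe^{2\lambda P/(r-1)}$. Choose $r$ with $2\lambda/(r-1)<h/4$, then $P$ large, and then $\rho$.
\end{proof}

The numbers $r,P,\rho$ are now fixed, with $\rho$ small. We build a tree whose \emph{nodes} of level $n$ are $n$-bounded intervals partitioning the circle. A node $I$ of level $n$ is \emph{long} if $Y_{nP}(I)$ has length in $[\rho,2\rho]$, and \emph{short} if this length is less than $\rho$. Start from a partition into long nodes of level $0$. To get the children of a node, apply Lemma~\ref{lem:yomdin}, and cut each resulting interval which is not short into long ones. So each node has at most $e^{hP/2}$ short children. Write $I_n(\theta)$ for the node of level $n$ containing $\theta$. If it is long and $n\ge1$, then
\begin{equation}\label{eq:long}
|I_n(\theta)|\asymp1/J_{nP}(\theta).
\end{equation}

\begin{lem}\label{lem:count}
\begin{enumerate}[label=(\roman*)]
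\item A node has at most $Ce^{hjP}$ descendants $j$ levels below it.
\item If $Y_t(I)$ has length at most $e^{-\lambda s}$, where $s\ge0$ and $t+s\le R$, then $\fn(I)\le Ce^{h(R-t-s)}$.
\item There is $L_0$ such that $\fn(I)\ge ce^{h(R-t)}$ whenever $1\le t\le R$ and $Y_t(I)$ has length at least $L_0$.
\end{enumerate}
\end{lem}
\begin{proof}
By (F2) and the area bound in (F3), the part of a circle of radius at least $1$ lying in a ball of radius $s$ has length at most $Ce^{hs}$. Hence a node has at most $Ce^{hiP}$ long descendants $i$ levels below it. Sorting descendants by their last long ancestor gives at most $\sum_{i\le j}Ce^{hiP}e^{h(j-i)P/2}$ of them. This proves (i). In (ii), the points counted lie in a ball of radius $R-t-s+C$.

For (iii), fix a large $r_0$ and then a much larger $r_1$. If $L_0$ is large, the length bound above gives a point $z=\gamma_\theta(t)$, $\theta\in I$, at distance more than $r_1$ from the two rays bounding $I$. So $\B(z,r_1)$ lies in the sector over $I$. Consider a ray through $\B(z,r_0)$. At time $R$ it is within $\operatorname{diam}S$ of an orbit point $y$, and $[o,y]$ meets $\B(z,r_1)$ by hyperbolicity. Thus $y$ is counted by $\fn(I)$. These rays have $\nu_o$-measure at least $ce^{-ht}$, and each $y$ accounts for measure at most $Ce^{-hR}$.
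\end{proof}

\subsection{Typical directions}

\begin{proof}[Proof of Proposition~\ref{pps:pencil}]
It suffices to prove the statement with $C\eps$ in place of $\eps$. In this proof, $C$ and $c$ do not depend on $\eps$, on $R$, or on the large integer $Q=Q(\eps)$ chosen below.

\emph{Step 1: heavy nodes are frequent.} Put $\kappa_0=ce^{-2hQP}$, with $c$ from Lemma~\ref{lem:count}(iii). Call a long node $I$ of level $n\ge1$ \emph{heavy} if $\fn(I)\ge\kappa_0e^{h(R-nP)}$. Consider a node of level $n$, with $(n+2Q)P\le R$. We claim that at most $Ce^{3hQP/2}$ of its descendants of level $n+2Q$ have no heavy ancestor among the levels $n+1,\dots,n+Q$.

Those with no long ancestor there number at most $e^{hQP/2}\cdot Ce^{hQP}$. Next, let $I$ be a long node of level $n+j$, $1\le j\le Q$, which is not heavy. By Lemma~\ref{lem:count}(iii), its image has length less than $L_0$ up to time $(n+2Q)P$. So $I$ has boundedly many long descendants at each level, and at most $Ce^{h(2Q-j)P/2}$ descendants at level $n+2Q$. There are at most $Ce^{hjP}$ such nodes $I$. Summing over $j$ proves the claim.

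Divide the levels into $K=\lfloor R/(2QP)\rfloor$ blocks of length $2Q$. A block is \emph{bad} for $\theta$ if no node $I_n(\theta)$ in its first half is heavy. By the claim and Lemma~\ref{lem:count}(i)--(ii), the directions with at least $\eps K$ bad blocks have mass at most
\[
Ce^{hR}\bigl(Ce^{-\eps hQP/2}\bigr)^K.
\]
Choose $Q$ so that the bracket is less than $\frac12$, and discard these directions.

For a remaining $\theta$, the times $nP$ with $I_n(\theta)$ heavy cut $[0,R]$ into gaps. Call a gap \emph{wide} if it is the first, the last, or longer than $3QP$. A run of $j\ge1$ bad blocks accounts for wide gaps of total length at most $5jQP$. Hence, for large $R$, the wide gaps have total length at most $3\eps R$.

\emph{Step 2: two further exclusions.} Let $q=\lceil\eps R/P\rceil$. By hyperbolicity there is $D_2\ge1$ such that any ray from $o$ meeting $\B(\gamma_\theta(t),D_1)$ passes within $D_2$ of $\gamma_\theta(t')$ for all $t'\le t$. Call a remaining $\theta$ typical if, for all $n\ge0$ and $n+q\le n'\le R/P$:
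\begin{enumerate}[label=(\alph*)]
\item $\gamma_\theta((n+q)P)$ is at distance more than $D_2$ from the rays bounding $I_n(\theta)$;
\item $|I_{n'}(\theta)|\le e^{-h(n'-n)P/2}|I_n(\theta)|$.
\end{enumerate}
There are at most $Ce^{hnP}$ nodes of level $n$. In each of them, (a) fails on a set of mass at most $Ce^{h(R-(n+q)P)}$, and (b) fails for at most $e^{h(n'-n)P/2}$ nodes of level $n'$. So the total mass lost is at most $CR^2e^{hR-h\eps R/2}$.

\emph{Step 3: properties (i)--(iii).} Every time lies within $4\eps R$ of a heavy time, and $\log J_t$ is Lipschitz for $t\ge1$. So (i) follows from (b) and~\eqref{eq:long}.

For $t\le C\eps R$, property (ii) is trivial. Otherwise, choose $n$ with $I_n(\theta)$ heavy and $t-4\eps R\le(n+q)P\le t$. The directions meeting $\B(\gamma_\theta(t),D_1)$ form an interval around $\theta$. By (a), it contains no endpoint of $I_n(\theta)$. Hence it lies in $I_n(\theta)$, and~\eqref{eq:long} gives (ii).

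By (a) again, $\theta$ is at distance at least $ce^{-\lambda qP}|I_n(\theta)|$ from the endpoints of $I_n(\theta)$. Use the variable $z=J_t(\theta)(\theta'-\theta)$. Since $I_n(\theta)$ is long and $n$-bounded, and $t-nP\le C\eps R$, the map $(z,t')\mapsto Y_{t'}(\theta')$ has first and second derivatives at most $e^{C\eps R}$ for $|z|\le e^{-C\eps R}$ and $|t'-t|\le1$. For $t\le C\eps R$, the same follows by flowing from $Y_0$. The projection of this map to $X$ has isometric differential at $(0,t)$. By the inverse function theorem, the second derivatives of its inverse $(J_t(\theta_o-\theta),r_o)$ are at most $e^{C\eps R}$ on a ball of radius $e^{-C\eps R}$, with a larger $C$. The vector field $\nabla r_o$ is $Y$ composed with this inverse. This proves (iii).

\emph{Step 4: property (iv).} Stop the tree at level $\lfloor R/P\rfloor$ and continue it by bisection. Let $\cP_k$ consist of the maximal nodes of length at most $2^{-k}$. Suppose that $[nP,n'P]$ is a gap which is not wide, that $nP\le(1-\eps)R$, and that $|I_{n'}(\theta)|\le2^{-k}<|I_n(\theta)|$. Then $I_{n'}(\theta)\subset\cP_k(\theta)\subset I_n(\theta)$, so
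\[
\fn(\cP_k(\theta))\ge\kappa_0e^{-3hQP}e^{h(R-nP)}.
\]
A subinterval of length $\kappa2^{-k}$ has an image of length at most $2\kappa$ at time $nP$. By Lemma~\ref{lem:count}(ii), its mass is at most $C\kappa^{h/\lambda}e^{h(R-nP)}$ for large $R$. So $\cP_k(\theta)$ is $\kappa$-spread if $\kappa$ is small in terms of $Q$. The other $k$ with $2^k\le J_R$ correspond to wide gaps or to times after $(1-\eps)R$. By~\eqref{eq:long} and (F2), there are at most $C\eps R$ of them.
\end{proof}

\section{Oscillation of the cross-ratio}\label{sec:osc}

We need the following uncertainty principle, which is proved in Appendix~\ref{sec:fup}.

\begin{lem}\label{lem:fup}
For $\kappa\in(0,1)$ there are $C,c>0$ with the following property. For $i=1,2$, let $\mu_i$ be a finite measure on an interval $I_i$, equipped with a grid such that $\cP^i_0=\{I_i\}$. Let $n\ge0$ be an integer and $2^n\le|\Theta|<2^{n+1}$. Let $G_i$ be the set of points whose atom in $\cP^i_k$ is $\kappa$-spread for all but $n/100$ of the integers $k\in[0,n]$. If $|f_i|\le\mathbf 1_{G_i}$, then
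\[
\Bigl|\iint f_1(x)f_2(y)e^{i\Theta xy}\,d\mu_1(x)\,d\mu_2(y)\Bigr|\le Ce^{-cn}\mu_1(I_1)\mu_2(I_2).
\]
\end{lem}

We can now prove the central estimate.

\begin{thm}\label{thm:bilinear}
For every $A>0$ there are $C,\delta_1>0$ with the following property. Let $b\ge2$ and $\frac4h\log b\le R_1,R_2\le A\log b$. Let $\cX,\cY\subset\Gamma o$ be such that, for all $x\in\cX$ and $y\in\cY$,
\[
|d(o,x)-R_1|\le1,\qquad|d(o,y)-R_2|\le1,\qquad d(o,[x,y])\le D.
\]
Then, for all functions $f_1,f_2$ of modulus at most $1$,
\[
\Bigl|\sum_{x\in\cX}\sum_{y\in\cY}f_1(x)f_2(y)e^{ib\,d(x,y)}\Bigr|\le Cb^{-\delta_1}e^{h(R_1+R_2)}.
\]
\end{thm}
\begin{proof}
We may assume that $b$ is large. Apply Proposition~\ref{pps:pencil} with $R=R_1+R_2$ and a small $\eps=\eps(A)$. We write $O_M$, $\preceq$ and $\approx$ for estimates which hold up to a factor $CM^C$, with an absolute exponent. We choose $\eps$ so that all such factors below are at most $b^{1/100}$, and so that $\eps R\le10^{-4}\log b$. A quantity is \emph{negligible} if it is $O(b^{-c}e^{hR})$. Using $\Gamma$, transport the measure, the grid and the typical directions to each $p\in\Gamma o$, and denote the first two by $\fn_p$ and $\cP^p_k$.

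\emph{Step 1: reference points.} Call a pair $(x,y)\in\cX\times\cY$ typical if each point is seen from the other in a typical direction. The map $(g^{-1}o,g'o)\mapsto gg'$ has bounded multiplicity on $\cX\times\cY$, because $go$ is close to the point of $[o,gg'o]$ at distance $R_1$ from $o$. Hence at most $Ce^{(h-c_0)R}$ pairs are atypical.

For $p\in\cX\cup\cY$, let $\Sigma_p$ be the interval of directions at $p$ which meet $\B(o,D+1)$, and let $V_p$ be its length. By (F3),
\begin{equation}\label{eq:cones}
\fn_x(\Sigma_x)\le Ce^{hR_2},\qquad\fn_y(\Sigma_y)\le Ce^{hR_1}.
\end{equation}
Let $p$ belong to a typical pair, let $\theta$ be the direction at $p$ of the other point, and let $t$ be a time at which this ray is within $D$ of $o$. Proposition~\ref{pps:pencil}(i)--(iii) gives
\begin{equation}\label{eq:V}
V_pJ_t(\theta)\approx1,\qquad V_pJ_R(\theta)\succeq b^2,\qquad[\theta-M^{-3}V_p,\theta+M^{-3}V_p]\subset\Sigma_p.
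\end{equation}

If $\#\cX\le e^{hR_1-c_0R/2}$, the whole sum is negligible. Otherwise, some $x_0\in\cX$ has at most $Ce^{hR_2-c_0R/2}$ atypical partners. We remove them from $\cY$ at negligible cost. Let $k_2$ be the least integer with $2^{-k_2}\le b^{-9/10}V_{x_0}$. Split $\cY$ into sets $\cY_K$, according to the atom $K\in\cP^{x_0}_{k_2}$ in which the points are seen.

In each non-empty $\cY_K$, choose a point $y_0$ with the fewest atypical partners. Let $\cX_K$ be the set of its typical partners; it contains $x_0$. The sum of the numbers $\#(\cX\setminus\cX_K)\cdot\#\cY_K$ is at most the number of atypical pairs. So it is enough to treat the sums over $\cX_K\times\cY_K$.

\emph{Step 2: the phase is a product of angles.} Fix $K$. Let $\gamma$ be the segment from $x_0$ to $y_0$, of length $R'$. Let $J^-(t),J^+(t)\ge0$ be the normal Jacobi fields along $\gamma$ which vanish at $x_0$ and $y_0$ respectively, with derivative of modulus $1$ there. Their Wronskian is $W=J^-(R')$. Let $\alpha(x)$ be the signed angle at $y_0$ from $x_0$ to $x$, and $\beta(y)$ the signed angle at $x_0$ from $y_0$ to $y$. We claim that there are a constant $C_1$, a sign, and functions $A_1,A_2$ such that
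\begin{equation}\label{eq:phase}
d(x,y)=A_1(x)+A_2(y)\pm W\alpha(x)\beta(y)+O_M(b^{-9/8})
\end{equation}
for all $x\in\cX_K$ and $y\in\cY_K$ with $d(x,x_0)>C_1$ and $d(y,y_0)>C_1$.

The sum of the curvatures at $\gamma(t)$ of the circles centred at $x_0$ and $y_0$ is $q(t)=W/(J^-J^+)(t)$. Reduction of order gives
\[
\frac1{q(t)}=\int_t^{R'}\Bigl(\frac{J^-(t)}{J^-(s)}\Bigr)^2ds.
\]
By (F2) and Proposition~\ref{pps:pencil}(i), $q\approx1$ on $[1,R'-1]$. Evaluating near $o$ and using~\eqref{eq:V}, we get
\begin{equation}\label{eq:W}
WV_{x_0}V_{y_0}\approx1.
\end{equation}
Put $\delta=b^{-9/20}$. By~\eqref{eq:V}, the quantity $2^{-k_2}J^-(t)$ is $\approx b^{-9/10}$ near $o$ and is large near $y_0$. So it equals $\delta$ at some intermediate time $t_*$, far from both ends. From now on $J^\pm$ and $q$ are evaluated at $t_*$. By~\eqref{eq:W}, $J^+V_{y_0}\approx1/(J^-V_{x_0})\approx\delta$. Therefore $J^+|\alpha(x)|\preceq\delta$ and $J^-|\beta(y)|\le\delta$.

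Let $N(z)$ be the unit-speed geodesic normal to $\gamma$, with $N(0)=\gamma(t_*)$. By Proposition~\ref{pps:pencil}(iii), the segments $[x,y_0]$ and $[x_0,y]$ cross $N$ at parameters
\begin{equation}\label{eq:z}
z_x=\pm J^+\alpha(x)+O_M(\delta^2),\qquad z_y=\pm J^-\beta(y)+O_M(\delta^2).
\end{equation}
For $p\in\{x_0,x,y_0,y\}$, set $\psi_p(z)=d(p,N(z))$ and $a_p=\psi_p'(0)$. We have $|\psi_p''|\le C$ near $0$ by (F2). The pairs $(x_0,y_0)$, $(x,y_0)$ and $(x_0,y)$ are typical, so $|\psi_p'''|\le M$ for $|z|\le1/(2M)$. Clearly $a_{x_0}=a_{y_0}=0$. Since $\psi_x'+\psi_{y_0}'$ vanishes at $z_x$, we have $|a_x|\preceq\delta$, and likewise $|a_y|\preceq\delta$. In particular, for $|z|\le1/(2M)$ the four points are seen from $N(z)$ almost perpendicularly to $N$, with $x,x_0$ on one side and $y,y_0$ on the other.

If $\psi_x'-\psi_{x_0}'$ vanished at such a $z$, then $x$ and $x_0$ would lie on one ray from $N(z)$. We would then have $d(x,x_0)=|\psi_x(z)-\psi_{x_0}(z)|\le|d(x,y_0)-d(x_0,y_0)|+C\le C_1$. So this function has constant sign. Taylor's formula at $z=\pm\sqrt\delta$ now gives $|\psi_x''(0)-\psi_{x_0}''(0)|\preceq\sqrt\delta$. The same holds for $y$ and $y_0$. Consequently, for $p\in\{x_0,x\}$, $p'\in\{y_0,y\}$ and $|z|\preceq\delta$,
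\begin{equation}\label{eq:taylor}
(\psi_p+\psi_{p'})'(z)=a_p+a_{p'}+qz+O_M(\delta^{3/2}).
\end{equation}
Thus $\psi_x+\psi_y$ has a critical point $z=-(a_x+a_y)/q+O_M(\delta^{3/2})$. The path from $x$ to $y$ through $N(z)$ has no corner, so it is the minimising geodesic. Integrating~\eqref{eq:taylor},
\[
d(x,y)=\psi_x(0)+\psi_y(0)-\frac{(a_x+a_y)^2}{2q}+O_M(\delta^{5/2}).
\]
Also,~\eqref{eq:taylor} gives $a_x=-qz_x+O_M(\delta^{3/2})$ and $a_y=-qz_y+O_M(\delta^{3/2})$. By~\eqref{eq:z}, the mixed term $a_xa_y/q$ equals $\pm qJ^+J^-\alpha\beta+O_M(\delta^{5/2})$. This proves~\eqref{eq:phase}.

\emph{Step 3: cancellation.} Let $k_1$ be the least integer with $2^{-k_1}\le M^{-3}V_{y_0}$, and split $\cX_K$ according to the atoms $I\in\cP^{y_0}_{k_1}$. By~\eqref{eq:V}, the atoms $I$ which occur lie in $\Sigma_{y_0}$, and the atoms $K$ which occur lie in $\Sigma_{x_0}$.

Rescale $I$ and $K$ by $2^{k_1}$ and $2^{k_2}$. The frequency becomes $\Theta=\pm bW2^{-k_1-k_2}$, and $|\Theta|\approx b^{1/10}$ by~\eqref{eq:W}. Let $n=\lfloor\log_2|\Theta|\rfloor$. By~\eqref{eq:V}, $2^{k_i+n}\le J_R(\theta)$ for every direction $\theta$ which occurs on side $i$. Since $\eps R\le n/100$, Proposition~\ref{pps:pencil}(iv) shows that these directions lie in the sets $G_i$ of Lemma~\ref{lem:fup}.

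The points excluded from~\eqref{eq:phase} are harmless. The boundedly many $x$ near $x_0$ contribute $O(e^{hR_2})$ in total. Along the direction of $y_0$, the mass of the atoms halves within $\lceil\log_2(1/\kappa)\rceil$ steps after each spread scale, and it is never less than $1$. Hence $\fn_{x_0}(K)\ge b^c$, and the boundedly many $y$ near $y_0$ contribute at most $Cb^{-c}e^{hR_1}\fn_{x_0}(K)$. The sum of this over $K$ is negligible by~\eqref{eq:cones}.

For the other pairs, the error in~\eqref{eq:phase} changes each term by $O_M(b^{-1/8})$, which is negligible in total. Absorb $e^{ibA_i}$ into $f_i$, and average the coefficients of points seen in the same direction. Lemma~\ref{lem:fup} bounds the sum over $I\times K$ by $Cb^{-c}\fn_{y_0}(I)\fn_{x_0}(K)$. We conclude by summing over $I$ and $K$ with~\eqref{eq:cones}.
\end{proof}

\begin{rmk}
Up to normalisation, $|d(x,y)+d(x_0,y_0)-d(x,y_0)-d(x_0,y)|$ is the Liouville mass of a box of geodesics, as in the rectangle formula of~\cite{Ota,FL}. Formula~\eqref{eq:phase} says that this box is nearly a parallelogram. Its opposite sides are nearly parallel simply because they do not cross. This is why no regularity of the stable and unstable bundles is needed.
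\end{rmk}

\section{Spectral gap}\label{sec:gap}

\subsection{The transfer operator}
Let $BV$ be the space of complex functions of bounded variation on the ordered set $\Lambda$, with norm $\|f\|=\|f\|_\infty+\Var f$. Functions are not identified almost everywhere. Define
\[
\cL_sf(\xi)=\sum_{e\in E}e^{-sF_e(\xi)}f(e\xi),\qquad\text{so that}\qquad\cL_s^nf(\xi)=\sum_{u\in E^n}e^{-sF_u(\xi)}f(u\xi).
\]
By Lemma~\ref{lem:coding}, this family is holomorphic for $\re s>h-\eps_0$, has spectral radius less than $1$ for $\re s>h$, and satisfies $\cL_h^*\nu=\nu$. Choose points $\xi_u\in[u]$ and put $\mathcal E_nf=\sum_{u\in E^n}f(\xi_u)\mathbf 1_{[u]}$. Cylinders are disjoint intervals, so $\sum_{u\in E^n}\Var_{[u]}f\le\Var f$. For $h-\eps\le\re s\le h+1$, estimating term by term with Lemma~\ref{lem:coding}(ii),(iv) gives
\begin{equation}\label{eq:LY}
\begin{gathered}
\|\cL_s^nf\|_\infty\le Ce^{C\eps n}\|f\|_\infty,\qquad\|\cL_s^n(1-\mathcal E_n)\|\le C|s|\vartheta^n,\\
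\Var\cL_s^nf\le C|s|e^{C\eps n}\|f\|_\infty+C\vartheta^n\Var f.
\end{gathered}
\end{equation}
The operator $\cL_s^n\mathcal E_n$ is a norm-convergent sum of operators of rank one. Hence the essential spectral radius of $\cL_s$ is at most $\vartheta$.

\begin{thm}\label{thm:dolgopyat}
There are $\eps,b_0,C,c>0$ such that $\|\cL_s^j\|\le C|s|^Ce^{-cj}$ for all $j\ge0$, whenever $h-\eps\le\re s\le h+1$ and $|\im s|\ge b_0$.
\end{thm}
\begin{proof}
Write $s=a-ib$. By complex conjugation we may assume that $b>0$. Put $\|f\|_b=\|f\|_\infty+b^{-1}\Var f$, and suppose that $\|f\|_b\le1$. Let $n=\lceil N\log b\rceil$, with $N$ so large that $\vartheta^n\le b^{-2}$ and $|u|\ge\frac4h\log(2b)+1$ for $u\in E^n$. We have
\[
\cL_s^{2n}f(\xi)=\sum_{u,v\in E^n}e^{-sF_u(v\xi)}e^{-sF_v(\xi)}f(uv\xi).
\]

Let $x=u^{-1}o$ and $y=vo$. The rays from $x$ and from $o$ through $y$ cross the wall $vw$ at $y$, so they end in $v\Omega$. By Lemma~\ref{lem:crofton}(i), $d(x,y)-|v|$ lies between the values of $F_u$ at their endpoints. So it differs from $F_u(v\xi)$ by at most $\osc_{v\Omega}F_u$. Now $\sum_v\osc_{v\Omega}F_u\le6D$ and $\sum_u\osc_{[u]}f\le b$. With Lemma~\ref{lem:coding}(iv), this gives
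\[
\cL_s^{2n}f(\xi)=\sum_{u,v}f(\xi_u)\,e^{-s(F_v(\xi)-|v|)}\,e^{-s\,d(x,y)}+O(b\vartheta^ne^{C\eps n}).
\]
If $A_0$ is a large constant and $\eps\le\eps_0/2$, the same lemma gives $\sum_{|u|>A_0n}e^{-a|u|}\le Ce^{-n}$. We may therefore restrict to $|u|,|v|\le A_0n$, at a cost $O(e^{-n+C\eps n})$.

The segment $[x,y]$ passes within $D$ of $o$, so $\Delta=|u|+|v|-d(x,y)$ lies in $[0,2D]$. On this interval we can write $e^{a\Delta}=\int k(t)e^{-it\Delta}dt$, where $k$ is a Schwartz function, uniformly in $a$. Thus
\[
e^{-s\,d(x,y)}=\int k(t)\,e^{-(a+it)(|u|+|v|)}e^{i(b+t)d(x,y)}\,dt.
\]
The range $|t|>b/2$ contributes $O(b^{-1}e^{C\eps n})$. For $|t|\le b/2$, sort the pairs by the integer parts of $|u|$ and $|v|$, and apply Theorem~\ref{thm:bilinear} to each of the $O(n^2)$ classes. We obtain
\[
\|\cL_s^{2n}f\|_\infty\le Cn^2e^{C\eps n}b^{-\delta_2},
\]
where $\delta_2>0$ does not depend on $\eps$. By~\eqref{eq:LY},
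\[
\|\cL_s^{3n}f\|_b\le Ce^{C\eps n}\bigl(\|\cL_s^{2n}f\|_\infty+\vartheta^n\bigr)\le b^{-\delta_2/2}
\]
if $\eps$ is small and $b$ is large. Iterate this bound, and use~\eqref{eq:LY} for the remainder of $j$ modulo $3n$.
\end{proof}

We turn to bounded frequencies. On the line $\re s=h$, the powers of $\cL_s$ are bounded by~\eqref{eq:LY}, so eigenvalues of modulus one are semisimple. Since $\cL_h^n1\asymp1$, the Ces\`aro means of these functions converge to some $\varrho\in BV$ with $\cL_h\varrho=\varrho$ and $\varrho\asymp1$. The probability measure $\mu=\varrho\nu$ is $\sigma$-invariant. It is ergodic, because $\mu(uA)\asymp\mu[u]\mu(A)$. Define $F(e\xi)=F_e(\xi)$ and $\bar F=\int F\,d\mu$. By Lemma~\ref{lem:coding}, $0<\bar F<\infty$.

\begin{cor}\label{cor:resolvent}
For some $\eps>0$, the resolvent $(1-\cL_s)^{-1}$ is meromorphic near the strip $h-\eps\le\re s\le h+1$, and is $O(|s|^C)$ there for large $|s|$. Its only pole is $s=h$. This pole is simple, with residue $f\mapsto\bar F^{-1}\varrho\int f\,d\nu$.
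\end{cor}
\begin{proof}
Suppose that $\cL_{h+ib}f=f$ with $f\ne0$. If $f$ vanished $\nu$-almost everywhere, it would vanish somewhere in each cylinder, and $\|\cL^n_{h+ib}f\|_\infty\le C\vartheta^n\Var f$ would force $f=0$. So it does not.

We have $|f|\le\cL_h|f|$, and the two sides have the same integral. So they agree almost everywhere, and by ergodicity $g=f/\varrho$ has constant non-zero modulus almost everywhere. Equality in the triangle inequality gives $e^{-ibF_e(\xi)}g(e\xi)=g(\xi)$ for almost every $\xi$. Hence $\cL_{h+ikb}(\varrho g^k)=\varrho g^k$ almost everywhere, for all $k\ge1$. If $b\ne0$, this contradicts Theorem~\ref{thm:dolgopyat}. If $b=0$, then $g$ is almost everywhere constant, and so $f$ is a multiple of $\varrho$ by the first paragraph.

Thus $1$ is a simple eigenvalue of $\cL_h$, and is not in the spectrum of $\cL_{h+ib}$ for $b\ne0$. The perturbed eigenvalue has derivative $-\bar F\ne0$ at $s=h$. We conclude by compactness and Theorem~\ref{thm:dolgopyat}.
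\end{proof}

\subsection{Counting closed geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $Z_n(s)=\sum_{u\in E^n}e^{-s\ell(u)}$. By Lemma~\ref{lem:coding}(v), $\log\zeta-\sum_nZ_n/n$ is holomorphic and bounded on $\re s>h-\eps_0/2$.

Let $j=\lfloor n/2\rfloor$, $u\in E^j$ and $v\in E^{n-j}$. The attracting fixed point of $uv$ lies in $[u]$, so the cocycle relation gives
\[
|\ell(uv)-F_{uv}(\xi_u)|\le\osc_{[v]}F_u+\osc_{[u]}F_v.
\]
Sum the first term over $v$ and the second over $u$, using Lemma~\ref{lem:coding}(ii),(iv). For $h-\eps\le\re s\le h+1$, we get
\begin{equation}\label{eq:trace}
Z_n(s)=\sum_{u\in E^j}\bigl(\cL_s^n\mathbf 1_{[u]}\bigr)(\xi_u)+O(|s|\vartheta^je^{C\eps n}).
\end{equation}
Moreover, $\sum_{u\in E^j}\|\cL_s^j\mathbf 1_{[u]}\|\le C|s|e^{C\eps n}$. If $\eps$ is small, Theorem~\ref{thm:dolgopyat} gives $|Z_n(s)|\le C|s|^Ce^{-cn}$ for $|\im s|\ge b_0$. In that region, $\log\zeta$ is therefore holomorphic and polynomially bounded.

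Now fix $s_0$ with $\re s_0=h$. Choose a circle centred at $0$, of radius in $(\vartheta,1)$, which avoids the spectrum of $\cL_{s_0}$. For $s$ near $s_0$, let $\Pi_s$ be the spectral projector for the exterior of this circle. It is holomorphic and has finite rank. In a small neighbourhood of $s_0$, the contribution of $1-\Pi_s$ to~\eqref{eq:trace} is $O(e^{-cn})$. By~\eqref{eq:LY}, the contribution of $\Pi_s$ is
\[
\tr(\Pi_s\cL_s^n\mathcal E_j)=\tr(\Pi_s\cL_s^n)+O(\vartheta^je^{C\eps n}).
\]
So near $s_0$, $\zeta(s)\det(1-\Pi_s\cL_s)$ extends holomorphically without zeros. By Corollary~\ref{cor:resolvent} and its proof, the determinant vanishes only at $s=h$, and to first order. This proves the assertion about $\zeta$. By Cauchy's estimate, $\zeta'/\zeta=O(|s|^C)$ for large $|s|$ in a strip $h-\eps\le\re s\le h+1$.

The passage to counting is the usual one (compare~\cite{PS}). The function $-\zeta'/\zeta$ is the Laplace--Stieltjes transform of $\psi(T)=\sum_{k\ell(\alpha)\le T}\ell(\alpha)$. Let $\psi_\eta$ be the convolution of $\psi$ with a non-negative smooth approximate identity of width $\eta$. Laplace inversion and a shift of the contour to $\re s=h-\eps$ give
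\[
\psi_\eta(T)=h^{-1}e^{hT}(1+O(\eta))+O(\eta^{-C}e^{(h-\eps)T}).
\]
Since $\psi$ is monotone, the choice $\eta=e^{-\delta T}$ with $\delta$ small yields $\psi(T)=e^{hT}/h+O(e^{(h-\delta)T})$. The terms with $k\ge2$ contribute $O(Te^{hT/2})$. Partial summation completes the proof.
\end{proof}

\subsection{Decay of correlations}
Let $\bar\mu$ be the invariant extension of $\mu$ to $E^{\Z}$. Given $\omega$, with chain $(w_i)$, let $T_n(\omega)$ be the smallest interval of $w$ containing the crossing points of all complete geodesics which cross both $w_{-n}$ and $w_n$. The planar order shows that this interval is usually tiny.

\begin{lem}\label{lem:thin}
We have $|T_n(\omega)|\le e^{-cn}$ outside a set of $\bar\mu$-measure $Ce^{-cn}$.
\end{lem}
\begin{proof}
The possible walls $w_{-n}$ cut off disjoint arcs, so they are ordered from left to right. The same holds for the possible walls $w_n$. Suppose that both walls of $\omega'$ are strictly to the left of those of $\omega$. The corresponding geodesics have unlinked endpoints, hence are disjoint, and so $T_n(\omega')$ and $T_n(\omega)$ are disjoint.

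Fix $z\in w$, and consider the pairs $(w_{-n},w_n)$ with $z\in T_n$. No two of them are strictly ordered in the same sense in both coordinates. So each is the leftmost among those with the same first wall, or the rightmost among those with the same second wall. These pairs therefore lie on the union of two graphs. The law of $(w_{-n},w_n)$ is at most $C$ times the product of its marginals, and their atoms have mass at most $C\vartheta^n$. Hence $\bar\mu\{z\in T_n\}\le C\vartheta^n$.

By Lemma~\ref{lem:coding}(i), $T_n(\omega)\subset\B(o,|\omega_0|+3D)$, and $\bar\mu\{|\omega_0|>n\}\le Ce^{-cn}$. Integrate over $z\in w\cap\B(o,n+3D)$ and apply Markov's inequality.
\end{proof}

Applying the lemma at two consecutive walls, we see that almost every chain is crossed by a unique geodesic $\gamma_\omega$. Let $\omega^+\in\Lambda$ be its forward endpoint, and parametrise it so that $B_{\omega^+}(o,\gamma_\omega(t))=t$. Let $p(\omega,t)\in T^1S$ be the projection of $\dot\gamma_\omega(t)$. Then
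\[
p(\omega,t+F(\omega))=p(\sigma\omega,t),\qquad\text{where }F(\omega)=F(\omega^+).
\]
A geodesic determines its chain, so $p$ embeds the suspension with roof $F$ into the geodesic flow. The roof need not be positive, but it is cohomologous to a positive function by Lemma~\ref{lem:coding}(ii). Since $\mu[u]\asymp e^{-h|u|}$, the Shannon--McMillan--Breiman theorem shows that $\mu$ has entropy $h\bar F$. By Abramov's formula, the image of $\bar F^{-1}\bar\mu\otimes dt$ has entropy $h$. It is therefore $m$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Write $S_jF$, $j\in\Z$, for the Birkhoff sums. A function $G$ on $E^{\Z}\times\R$ defines the function $G^\sharp(\omega,t)=\sum_jG(\sigma^j\omega,t-S_jF(\omega))$ on the suspension. A \emph{cell} of depth $n$ is a set $U=[u.v]$ of sequences with prescribed words $\omega_{-n}\cdots\omega_{-1}=u$ and $\omega_0\cdots\omega_{n-1}=v$. Fix $A_0$ so large that the cells with $\max(|u|,|v|)>A_0n$ have total measure at most $Ce^{-n}$. The other cells are called \emph{moderate}; there are at most $e^{Cn}$ of them.

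\emph{Step 1: elementary observables.} Let $U=[u.v]$ and $U'=[u'.v']$ be moderate cells. Let $g,g'$ be smooth functions supported in $[-n,n]$, and put $k(y)=\int g(t)g'(t-y)\,dt$. Unfolding gives
\begin{equation}\label{eq:unfold}
\int(\mathbf 1_Ug)^\sharp\cdot(\mathbf 1_{U'}g')^\sharp\circ\varphi_\tau\,dm=\frac1{\bar F}\sum_{j\in\Z}\int_{U\cap\sigma^{-j}U'}k(S_jF-\tau)\,d\bar\mu.
\end{equation}
If $\tau\ge Cn$, only the terms with $j\ge n$ contribute. For these, with $s=h+z$,
\[
\int_{U\cap\sigma^{-j}U'}e^{-zS_jF}d\bar\mu=\int_{[v']}e^{-sF_{u'}(\xi)}\bigl(\cL_s^{j-n}f_U\bigr)(u'\xi)\,d\nu(\xi),
\]
where $f_U=\mathbf 1_{[v]}\cL_h^n(\varrho\mathbf 1_{[u]})$ has bounded norm in $BV$. Write $k$ as an inverse Laplace integral over $\re z=1$. Summing over $j$ produces $(1-\cL_s)^{-1}f_U$. By Corollary~\ref{cor:resolvent}, we can move the contour to $\re z=-\eps$. The pole contributes $\bar F^{-2}\bar\mu(U)\bar\mu(U')\int g\int g'$ to~\eqref{eq:unfold}, which is the product of the means. The remainder is at most $e^{Cn-\eps\tau}\|g\|_{C^l}\|g'\|_{C^l}$ for some fixed $l$.

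\emph{Step 2: approximation.} Assume that $\|\Phi\|_{C^a},\|\Psi\|_{C^a}\le1$. By telescoping, $\Phi\circ p=G^\sharp$, where
\[
G(\omega,t)=(\mathbf 1_{t\ge0}-\mathbf 1_{t\ge F(\omega)})\,\Phi(p(\omega,t)).
\]
We claim that, outside cells of depth $n$ of total measure $Ce^{-cn}$, each of the following oscillates by at most $Ce^{-cn}$ on a cell:
\begin{enumerate}[label=(\alph*)]
\item the points where $\gamma_\omega$ crosses $w_0$ and $w_1$;
\item the roof $F$;
\item $B_{\omega^+}(o,z)$, uniformly in $z\in w\cap\B(o,n)$.
\end{enumerate}
For (a), apply Lemma~\ref{lem:thin} to $\omega$ and $\sigma\omega$. For (b), use $\Var F_e\le6D$ and Markov's inequality. For (c), the oscillation on $[v]$ is at most the integral over $z'\in w\cap\B(o,n)$ of the angle under which $v\Omega$ is seen from $z'$. The sum of these integrals over $v\in E^n$ is at most $4\pi n$, and Markov's inequality applies again.

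Keep only the moderate cells which satisfy (a)--(c) and $|\omega_0|\le\eta n$, where $\eta>0$ is small. On such a cell, (a) and (F2) control the geodesic, and (c) controls its parametrisation. So $p(\cdot,t)$ oscillates by at most $Ce^{C\eta n-cn}$ for $|t|\le\eta n+2D$. This is exponentially small for a suitable $\eta$.

In each cell $U$ which is kept, choose a point $\omega_U$, and let $g_U$ be $G(\omega_U,\cdot)$ mollified at scale $e^{-n}$. Put $\Phi_n=\sum_U(\mathbf 1_Ug_U)^\sharp$. The discarded cells have exponentially small measure, and $F\in L^2(\mu)$. Hence $\|\Phi-\Phi_n\|_{L^1(m)}\le Ce^{-cn}$. Also $\|\Phi_n\|_\infty\le Cn$ by Lemma~\ref{lem:coding}(ii), and $\|g_U\|_{C^l}\le e^{Cn}$. Define $\Psi_n$ in the same way. By Step~1, the correlation of $\Phi$ and $\Psi$ at a time $\tau\ge Cn$ is at most
\[
Cne^{-cn}+e^{Cn-\eps\tau}.
\]
Taking $n$ to be a small multiple of $\tau$ completes the proof.
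\end{proof}

\appendix
\section{An uncertainty principle for measures spread at most scales}\label{sec:fup}

We follow the induction of~\cite{DJ}. There the measures are regular at all scales. Here a supermartingale keeps track of the scales at which there is a gain.

\begin{proof}[Proof of Lemma~\ref{lem:fup}]
Normalise the $\mu_i$ to be probability measures, and ignore atoms of mass zero. Choose $\eta\in(0,\frac12)$ and an integer $L$, depending only on $\kappa$, so that $\rho=2^{-L}$ satisfies
\begin{equation}\label{eq:choice}
\rho\le\kappa/4,\qquad2(2\sqrt\eta+8\rho)^2<\kappa^4/1024.
\end{equation}
We may assume that $n\ge4L$.

\emph{Step 1: choice of scales.} Call $k\in[0,n]$ bad for $x\in I_1$ if $\cP^1_k(x)$ is not spread, and bad for $y\in I_2$ if $\cP^2_{n-k}(y)$ is not spread. For a point of $G_i$, at most $L/10$ residue classes modulo $L$ contain more than $n/(10L)$ bad integers. Split each $f_i$ into $2^L$ pieces according to this set of classes. At the cost of a constant factor, we may then assume that there is $j\in[0,L)$ such that, at every point where $f_1$ or $f_2$ is non-zero, at most $n/(10L)$ of the integers
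\[
k_l=j+lL,\qquad0\le l\le N=\lfloor(n-j)/L\rfloor,
\]
are bad. Use the same formula for $k_{-1}$ and $k_{N+1}$, and put $\mathcal A_l=\cP^1_{k_l}$ and $\mathcal B_l=\cP^2_{n-k_l}$.

\emph{Step 2: the recursion.} For $K\in\mathcal B_l$, choose $y_K\in K$. For $I\in\mathcal A_{l+1}$, set
\begin{gather*}
H_K(x)=\frac1{\mu_2(K)}\int_Kf_2(y)e^{i\Theta x(y-y_K)}d\mu_2(y),\\
\mathcal N_l(I,K)=\max\Bigl(\sup_I|H_K|,\ \frac{2^{-k_l}}8\sup_I|H_K'|\Bigr).
\end{gather*}
Then $\mathcal N_{-1}(I,K)\le1$, and this quantity vanishes if $f_2=0$ on $K$.

Now let $l\ge0$, $I\in\mathcal A_l$ and $K\in\mathcal B_l$. Write $\mathbb E$ for the average over the atoms $K'\in\mathcal B_{l-1}$ contained in $K$, weighted by their mass. Put $\mathcal R^2=\mathbb E\,\mathcal N_{l-1}(I,K')^2$. We have
\[
H_K(x)=\mathbb E\,Z_{K'}(x),\qquad Z_{K'}(x)=e^{i\Theta x(y_{K'}-y_K)}H_{K'}(x).
\]
On $I$, this gives $|H_K|\le\mathcal R$ and $|H_K'|\le(2+8\rho)2^{k_l}\mathcal R\le4\cdot2^{k_l}\mathcal R$. So for each $I'\in\mathcal A_{l+1}$ contained in $I$,
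\begin{equation}\label{eq:rec}
\mathcal N_l(I',K)\le\max\bigl(\sup_{I'}|H_K|,\ \mathcal R/2\bigr)\le\mathcal R.
\end{equation}

\emph{Step 3: the gain.} Suppose that $I$ and $K$ are spread. We claim that the set $\{x\in I:|H_K(x)|^2>(1-\eta)\mathcal R^2\}$ has diameter at most $\kappa2^{-k_l}/2$.

Otherwise, take two of its points $x_1,x_2$ at a larger distance. Put $t=\Theta(x_2-x_1)$ and $r=2^{k_l-n}$, so that $\kappa/2\le|t|r\le2$. We have
\begin{gather*}
\mathbb E|Z_{K'}(x_i)-H_K(x_i)|^2\le\eta\mathcal R^2,\\
|Z_{K'}(x_2)-e^{it(y_{K'}-y_K)}Z_{K'}(x_1)|\le8\rho\,\mathcal N_{l-1}(I,K').
\end{gather*}
Therefore $\mathbb E|H_K(x_2)-e^{it(y_{K'}-y_K)}H_K(x_1)|^2\le(2\sqrt\eta+8\rho)^2\mathcal R^2$. Dividing by $|H_K(x_1)|^2$, we see that the variance of $e^{ity_{K'}}$ is at most $2(2\sqrt\eta+8\rho)^2$.

On the other hand, $K$ is spread. So for each $K'$, the atoms $K''$ with $|y_{K''}-y_{K'}|>\kappa r/4$ carry at least half of the mass. For these, $|e^{ity_{K''}}-e^{ity_{K'}}|\ge\kappa^2/16$. The variance is thus at least $\kappa^4/1024$, which contradicts~\eqref{eq:choice}. This proves the claim.

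The atoms $I'$ which meet the set in the claim lie in an interval of length $\kappa2^{-k_l}$. Since $I$ is spread, the other atoms $I'$ carry at least half of its mass. Call them \emph{gaining for $K$}. By~\eqref{eq:rec}, they satisfy $\mathcal N_l(I',K)^2\le(1-\eta)\mathcal R^2$.

\emph{Step 4: accumulation.} Let $g_l(x,y)\in\{0,1\}$ indicate that $\mathcal A_l(x)$ and $\mathcal B_l(y)$ are both spread. Let $\chi_l(x,y)\in\{0,1\}$ indicate that, in addition, $\mathcal A_{l+1}(x)$ is gaining for $\mathcal B_l(y)$. Let $Y$ be the union of the atoms of $\mathcal B_{-1}$ on which $f_2$ is not identically zero. Iterating the recursion gives
\[
\sum_{K\in\mathcal B_N}\mu_2(K)|H_K(x)|^2\le\int_Y\prod_{l=0}^N\bigl(1-\eta\chi_l(x,y)\bigr)\,d\mu_2(y).
\]
For fixed $y$, the function $\chi_l$ is $\mathcal A_{l+1}$-measurable, and its conditional expectation given $\mathcal A_l$ is at least $g_l/2$. Hence
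\[
\int\prod_{l=0}^N(1-\eta\chi_l)(1-\eta/2)^{-g_l}\,d\mu_1\le1.
\]
If $f_1(x)\ne0$ and $y\in Y$, then $\sum_lg_l\ge N+1-n/(5L)\ge n/(2L)$. It follows that
\[
\sum_{K\in\mathcal B_N}\mu_2(K)\int|f_1H_K|^2d\mu_1\le(1-\eta/2)^{n/(2L)}.
\]
The double integral in the lemma has modulus at most $\sum_K\mu_2(K)\int|f_1H_K|\,d\mu_1$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\end{document}
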